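\documentclass[secnumarabic,12pt,tightenlines,eqsecnum,aps,amsmath,amssymb,nofootinbib,prd]{revtex4-1}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Asymptotic completeness for scalar fields coupled to a nonlinear dynamical boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We quantize a massless scalar field on a $2+1$ dimensional half-space whose boundary carries a self-interacting field. For a class of exponential potentials of arbitrary strength we construct the Hamiltonian on a null plane, with no cutoffs, and prove that the theory is causal and Poincar\'e covariant along the boundary. We then show that it is asymptotically complete at all energies and that its scattering operator produces particles. In particular the boundary supports no states of its own: every state is a scattering state of bulk quanta. The same results hold in $3+1$ dimensions for a field coupled to a dynamical edge.
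\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The purpose of this paper is to decide whether a dynamical boundary adds states of its own to a quantum field theory when the dynamics is nonlinear. Barbero, Ju\'arez-Aubry, Margalef-Bentabol and Villase\~nor \cite{BJMV} considered a linear string with point masses at its ends. They showed that its Fock space has no natural splitting into factors for the masses and the string, and they proposed nonlinear and higher dimensional systems as the next step. The higher dimensional linear theory, governed by boundary conditions of Wentzell type, was developed by Zahn \cite{Zahn}; see also \cite{DFJ,JW}. That a massive boundary mode may leak into a bulk continuum is known from linear brane models \cite{DRT}.

In a linear theory the list of states can be read off from a one-particle operator. Once interactions are present one has to exclude bound states of any number of quanta, and any other way of keeping energy on the boundary forever. This is the problem of \emph{asymptotic completeness}, one of the main open problems of local relativistic quantum field theory (see \cite{DG,Kruse} for its status). It has been solved for models with factorizing S-matrices \cite{Lechner} and for certain wedge-local deformations \cite{DT,DD}, none of which produce particles. For $P(\phi)_2$ it is known at weak coupling in the two and three particle regions \cite{SZ,CD}, and in the presence of a spatial cutoff \cite{DerG}. We know of no earlier proof, valid at all energies, for a local relativistic model without cutoffs in which particles are produced.

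We give such a proof here. The model is a free massless field on a half-space, whose boundary value is a $1+1$ dimensional field with an exponential self-interaction of the type introduced by H\o egh-Krohn \cite{HK}. The potential has to satisfy a scaling condition, but its strength is arbitrary. We construct the theory, prove that it is causal, and prove that the M\o ller operators are unitary and that the scattering is inelastic.

We quantize on a null plane \cite{Dirac,LKS}. Exponential interactions have been treated formally in this way before \cite{Burkardt}. The arguments rest on three observations. First, on a null plane the Wick ordered interaction is a sum of squares. Second, it is a limit of noncommutative Dirichlet forms in the sense of \cite{GL,Cipriani}, and this forces causality. This step uses the commutation relations of Borchers \cite{Borchers}; a different converse to his theorem was given by Davidson \cite{Davidson}, and the linear case is covered by Longo and Witten \cite{LW}. Third, only timelike frequencies on the boundary can radiate, while the spacelike ones are controlled by a virial identity in the tradition of Derrick and Morawetz \cite{Derrick,Morawetz}. The resulting estimate does not depend on the number of quanta, and it leads to completeness through the smoothness method of Kato and Lavine \cite{Kato,Lavine}.

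The paper is organized as follows. Section \ref{classical} describes the classical system. In section \ref{Fock} we define the quantum theory and state the results. Causality is proved in section \ref{causality}, and completeness and particle production in section \ref{scattering}, where we also return to the question of factorization. Section \ref{four} treats the $3+1$ dimensional model and section \ref{conclusions} contains our conclusions. The estimates needed to define and approximate the Hamiltonian are collected in an appendix. Sections \ref{causality} and \ref{scattering} can be read independently of each other.

\section{Classical description}\label{classical}

\subsection{Lagrangian and field equations}

Let $\phi(t,x,z)$ be a real field on $z\geq0$ and let $q:=\phi|_{z=0}$. With $\Box:=\partial_t^2-\partial_x^2$, the action
\[
\frac12\int_{z>0}\big(\phi_t^2-\phi_x^2-\phi_z^2\big)\,\dd t\,\dd x\,\dd z+\int\Big(\frac12\big(q_t^2-q_x^2\big)-U(q)\Big)\,\dd t\,\dd x
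\]
gives the equations
\begin{equation}\label{eom}
\Box\phi-\partial_z^2\phi=0\quad(z>0)\,,\qquad \Box q+U'(q)=\partial_z\phi|_{z=0}\,.
\end{equation}
For fields independent of $x$ this is a string ending on a point mass. Any positive coefficient in front of the bulk term can be absorbed in the unit of length, so the coupling between bulk and boundary is arbitrary. We set $\hbar=1$ and take
\begin{equation}\label{potential}
U(q)=\frac{m^2}{2}q^2+\frac12\int\big(e^{\beta q}-1-\beta q\big)\,\dd\nu(\beta)\,.
\end{equation}
Throughout the paper $m>0$, and $\nu\neq0$ is a positive measure on $[-b,b]\setminus\{0\}$ with $b^2<4\pi$ and $\int\beta^2\dd\nu<\infty$. We also assume that there is $c>0$ such that
\begin{equation}\label{scaling}
\int F(r\beta)\,\dd\nu(\beta)\leq r^c\int F(\beta)\,\dd\nu(\beta)\qquad\text{for all Borel }F\geq0\,,\ 0<r<1\,.
\end{equation}
This holds if $\dd\nu=\kappa(\beta)|\beta|^{-1-c}\dd\beta$, with $0<c<2$ and $\kappa$ bounded and non-increasing in $|\beta|$ on each side of the origin. For example, $\dd\nu=g\beta^{-2}\dd\beta$ on $[-b,b]$ gives
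\[
U''(q)=m^2+g\,\frac{\sinh bq}{q}\,,
\]
and every $g>0$ is allowed.

We use the coordinates $s=(t+x)/2$ and $y=(t-x)/2$, in which $\Box=\partial_s\partial_y$. Two points are spacelike separated when $4(s-s')(y-y')<|z-z'|^2$.

\subsection{The linear problem}

As in \cite{BJMV,Zahn}, the natural space for the transverse variable is
\[
\mathfrak{k}:=L^2\big([0,\infty),\delta_0+\dd z\big)=\mathbb{C}e\oplus L^2(\R_+)\,,
\]
where $e$ is the indicator function of the boundary point. Let $K$ be the self-adjoint operator of the form $m^2|u(0)|^2+\int|u'|^2$, defined on continuous $H^1$ functions. Then $K\geq m^2|e\rangle\langle e|$. If $K_D$ is the Dirichlet Laplacian on $\R_+$, every $u\in\mathrm{Dom}\,K_D$ lies in $\mathrm{Dom}\,K$, and
\begin{equation}\label{KKD}
Ku=K_Du-u'(0)\,e\,.
\end{equation}
For $\lambda\notin[0,\infty)$ one finds $(K-\lambda)^{-1}e=D(\lambda)e^{-\sqrt{-\lambda}\,z}$, where
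\begin{equation}\label{D}
D(\lambda)^{-1}=m^2-\lambda+\sqrt{-\lambda}\,.
\end{equation}
For $\lambda>0$ we use the limit from the upper half-plane, $D(\lambda)^{-1}=m^2-\lambda-i\sqrt\lambda$. Thus $|D(\lambda)|^{-1}$ is comparable to $1+|\lambda|$ on the real axis. The vector $e$ is cyclic, and $K$ is purely absolutely continuous. The spectral density of $e$ is
\begin{equation}\label{sigma}
\sigma(\lambda)=\frac1\pi\,\frac{\sqrt\lambda}{(m^2-\lambda)^2+\lambda}\,,\qquad 0<\sigma(\lambda)\leq C\sqrt\lambda\quad(\lambda>0)\,.
\end{equation}
By Plancherel's theorem,
\begin{equation}\label{smoothing}
\int_\R|\langle e,e^{-i\tau K}u\rangle|^2\dd\tau=2\pi\langle u,\sigma(K)u\rangle\,.
\end{equation}

The following formal remark motivates section \ref{scattering}. A boundary mode $e^{-i(\omega s+py)}$ radiates exactly when $\lambda=p\omega>0$. If a solution does not radiate, multiplying the boundary equation by $q$ and integrating gives $\int(|\lambda|+|\lambda|^{1/2})|\widehat q\,|^2+\int qU'(q)=0$, and hence $q=0$. Condition \eqref{scaling} is what makes this sign survive Wick ordering.

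\section{Fock quantization}\label{Fock}

\subsection{Construction of the Fock space and the Hamiltonian}

The canonical commutation relations on the null plane $s=0$ are represented on the symmetric Fock space $\F$ over
\[
\mathfrak{h}:=L^2(\R_+,\dd p)\otimes\mathfrak{k}\,.
\]
We write $\Omega$ for the vacuum, $N$ for the number operator and $\Pi_n$ for the projection onto the $n$-particle space $\F_n$. We put $\varphi(f):=a(f)+a^*(f)$ and $W(f):=e^{i\varphi(f)}$. Quadratic forms are denoted $A[\Psi]$, and the associated sesquilinear forms $A[\Phi,\Psi]$. Define
\[
P:=\dd\Gamma(p)\,,\qquad H_0:=\dd\Gamma(h_0)\,,\quad h_0:=K/p\,,\qquad G:=\dd\Gamma\big(p^{-1}|e\rangle\langle e|\big)\,.
\]
Here $P$ generates translations in $y$, and $H_0$ generates the translations in $s$ of the linear theory. Notice that $m^2G\leq H_0$. The annihilation part of the boundary field is
\[
q^+(y):=a(k_y)\,,\qquad k_y(p):=(4\pi p)^{-1/2}e^{ipy}\,e\,,
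\]
and $\int\|q^+(y)\Psi\|^2\dd y=\frac12G[\Psi]$.

The interaction is the Wick ordered integral of $2U(q)-m^2q^2$ over $y$. All momenta $p$ are positive, so monomials containing only creation or only annihilation operators have zero integral. What remains is
\begin{equation}\label{V}
V[\Psi]:=\int\dd\nu(\beta)\int_\R\dd y\,\|B_\beta(y)\Psi\|^2\,,\qquad B_\beta(y):=e^{\beta q^+(y)}-1\,.
\end{equation}
Lemma \ref{Bbound} shows that each component $\Pi_jB_\beta(\cdot)\Psi$ is well defined when $G[\Psi]<\infty$. The norm in \eqref{V} is the sum over these components, so $V[\Psi]\in[0,\infty]$. We set
\[
\mathcal{Q}:=\{\Psi:\ H_0[\Psi]+V[\Psi]<\infty\}\,.
\]
Let $\mathcal{D}$ be the span of the vectors $a^*(f_1)\cdots a^*(f_n)\Omega$, $n\geq0$, with $f_i\in C_c^\infty(0,\infty)\otimes\mathrm{Dom}\,K$.

Boosts act by the second quantization $\Delta^{i\tau}$ of $f(p)\mapsto e^{-\pi\tau}f(e^{-2\pi\tau}p)$. The reflection $(t,x)\mapsto(-t,-x)$ acts by the second quantization $J$ of complex conjugation.

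\begin{proposition}\label{construction}
The form $H_0+V$ is closed on $\mathcal{Q}$, and $\mathcal{D}$ is a core for it. The associated operator $H\geq H_0$ commutes with $P$ and $J$, annihilates $\Omega$, and satisfies
\begin{equation}\label{boost}
\Delta^{i\tau}H\Delta^{-i\tau}=e^{2\pi\tau}H\,,\qquad\Delta^{i\tau}P\Delta^{-i\tau}=e^{-2\pi\tau}P\,.
\end{equation}
\end{proposition}

The first sentence is proved in appendix \ref{domain}. The rest follows by applying the translations, $\Delta^{i\tau}$ and $J$ to $k_y$ in \eqref{V}. We therefore have a unitary representation of the Poincar\'e group of the boundary, with positive energy $(H+P)/2$ and a unique vacuum.

\subsection{Statement of the results}

Put $\alpha_s(A):=e^{isH}Ae^{-isH}$. Let $I\subset\R$ be an open interval and $Z\subset[0,\infty)$ a relatively open set. We let $\mathfrak{A}(s,I,Z)$ be the von Neumann algebra generated by the operators $\alpha_s(W(f))$ with
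\begin{equation}\label{test}
f(p)=p^{-1/2}\psi(p)\,v\,,\qquad\psi(p)=\int u'(y)e^{ipy}\dd y\,.
\end{equation}
Here $u\in C_c^\infty(I)$ is real, and $v$ is either a real function in $C_c^\infty(Z\setminus\{0\})$ or, if $0\in Z$, the vector $e$. These are the exponentials of the field $\partial_y\phi$ smeared over $\{s\}\times I\times Z$. The algebras attached to any one null plane act irreducibly on $\F$.

\begin{theorem}[Causality]\label{thm:causal}
If $\{s\}\times I\times Z$ and $\{s'\}\times I'\times Z'$ are spacelike separated, then $\mathfrak{A}(s,I,Z)$ and $\mathfrak{A}(s',I',Z')$ commute.
\end{theorem}

\begin{theorem}[Asymptotic completeness]\label{thm:AC}
The M\o ller operators
\[
M_\pm:=\operatorname*{s-lim}_{s\to\pm\infty}e^{isH}e^{-isH_0}
\]
exist and are unitary on $\F$. They intertwine the free and the interacting representations of the Poincar\'e group of the boundary.
\end{theorem}

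\begin{theorem}[Particle production]\label{thm:prod}
The scattering operator $S:=M_+^*M_-$ does not map $\F_1$ into itself. Some incoming single quantum therefore has a nonzero probability of leaving as two or more.
\end{theorem}

Since $P$ commutes with both $H$ and $H_0$, the operators $M_\pm$ are also the M\o ller operators for ordinary time, whose generators are $(H+P)/2$ and $(H_0+P)/2$.

\subsection{Two regularizations}\label{regularizations}

For $k\in\mathfrak{h}$ let $T(k):=e^{a(k)}$ be the adjoint of the operator $e^{a^*(k)}$ defined on finite-particle vectors. In the Schr\"odinger representation of $\varphi(k)$ it is a translation. It follows that
\begin{equation}\label{shift}
\|T(k)\Psi\|^2=e^{-\|k\|^2/2}\,\|e^{\varphi(k)/2}\Psi\|^2\,,
\end{equation}
with equality of domains. For $0<\eps<1$ consider the closed forms
\begin{equation}\label{Veps}
V_\eps[\Psi]:=\int\dd\nu_\eps(\beta)\int\dd y\,w_\eps(y)\,\|(T(\beta k^\eps_y)-1)\Psi\|^2\,,
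\end{equation}
with either of the following choices.

\medskip
\noindent(I) $\ \nu_\eps=\nu$, $\ w_\eps=1$ and $k_y^\eps=\mathbf{1}_{[\eps,1/\eps]}(p)\,k_y$.

\medskip
\noindent(II) $\ \nu_\eps$ is the restriction of $\nu$ to $|\beta|\geq\eps$, $\ w_\eps(y)=(1+\eps^2y^2)^{-1}$, and
\[
k^\eps_y(p)=(4\pi p)^{-1/2}F_\eps(py)\,e\,,\qquad F_\eps(u):=\frac{-iu\,e^{iu}}{(\eps-iu)(1-i\eps u)}\,.
\]

The first choice conserves $P$, and the second respects localization. Let $H_\eps$ be the operator of the form $H_0+V_\eps$. We write $H_\perp$ and $H_{\eps,\perp}$ for the operators obtained by restricting the forms of $H$ and $H_\eps$ to $\F_{\geq2}:=(\F_0\oplus\F_1)^\perp$. The following result is proved in appendix \ref{approximation}.

\begin{proposition}\label{approx}
For both choices, $H_\eps\to H$ and $H_{\eps,\perp}\to H_\perp$ in the strong resolvent sense as $\eps\to0$. Moreover, if $\Psi_\eps\to\Psi$ weakly and $G[\Psi_\eps]$ is bounded, then $V[\Psi]\leq\liminf V_\eps[\Psi_\eps]$.
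\end{proposition}

\section{Causality}\label{causality}

\subsection{Half-line algebras and the natural cone}

We say that $f\in\mathfrak{h}$ is \emph{localized in $y>a$} if $e^{-ipa}\sqrt p\,f(p)$ is the boundary value of a function $\widetilde f$, analytic for $\im p>0$ and real on the imaginary axis, with
\[
\sup_{0<\theta<\pi}\int_0^\infty\|\widetilde f(re^{i\theta})\|^2\,\frac{\dd r}{r}<\infty\,.
\]
It is localized in $y<a$ if $\overline f$ is localized in $y>-a$. The vectors \eqref{test} have the expected localization.

Let $\M$ be generated by the $W(f)$ with $f$ localized in $y>0$. We use the following standard facts \cite{EO,LW}. The vector $\Omega$ is cyclic and separating for $\M$, with modular objects $\Delta$ and $J$. The commutant $\M'=J\M J$ is generated by the $W(f)$ with $f$ localized in $y<0$. Finally $\M$ is a factor of type III, because $\Omega$ is the only vector fixed by $\Delta^{i\tau}$ \cite{Longo}.

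The natural cone $\mathcal{P}$ is the closure of $\{AJAJ\Omega:A\in\M\}$. By Kaplansky's theorem it suffices to take for $A$ finite combinations of Weyl operators. The cone is self-dual, it is preserved by each $AJAJ$, and it equals the closure of $\Delta^{1/4}\M_+\Omega$. The map $A\mapsto\Delta^{1/4}A\Omega$ is an order isomorphism from $\{A\in\M:0\leq A\leq1\}$ onto $\mathcal{P}\cap(\Omega-\mathcal{P})$. For these facts see \cite[Section 2.5.4]{BR}.

For $s\leq0$ the operator function $\tau\mapsto\exp(ise^{2\pi\tau}H)$ is bounded and analytic in the strip $-\frac14\leq\im\tau\leq0$. Continuing \eqref{boost} to $\tau=-i/4$ gives
\begin{equation}\label{continuation}
\Delta^{1/4}e^{isH}\Psi=e^{sH}\Delta^{1/4}\Psi\,,\qquad s\leq0\,,\quad\Psi\in\mathrm{Dom}\,\Delta^{1/4}\,.
\end{equation}
The same identity holds for $H_0$. For $s\leq0$ the function $e^{isK/p}$ is an analytic contraction for $\im p>0$, real on the imaginary axis. Hence $e^{isH_0}\M e^{-isH_0}\subset\M$, and \eqref{continuation} shows that $e^{-tH_0}$ preserves $\mathcal{P}$ for $t\geq0$.

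\begin{lemma}\label{creation}
Let $k=\overline k\in\mathfrak{h}$, and let $A\in\M$ be a finite combination of Weyl operators. Then $e^{a^*(k)}AJAJ\Omega\in\mathcal{P}$.
\end{lemma}

\begin{proof}
We have $e^{a^*(k)}W(f)=e^{-i\langle f,k\rangle}W(f)e^{a^*(k)}$ and $JW(f)J=W(-\overline f)$. Since $k$ is real, the scalar factors for $f$ and $-\overline f$ are complex conjugates. Therefore $e^{a^*(k)}AJAJ\Omega=\widetilde AJ\widetilde AJ\,e^{a^*(k)}\Omega$ for some $\widetilde A\in\M$.

It remains to consider $e^{a^*(k)}\Omega=e^{\|k\|^2/2}W(-ik)\Omega$. For $f$ localized in $y>0$ we have $W(f-\overline f)\Omega=W(f)JW(f)J\Omega\in\mathcal{P}$. The vectors $f-\overline f$ are dense among the purely imaginary ones. Indeed, let $\delta$ be the restriction of $\Delta$ to $\mathfrak{h}$, which has no eigenvalues, and let $l$ be imaginary with compact $\delta$-spectrum in $(0,\infty)\setminus\{1\}$. Then $f=(1-\delta^{1/2})^{-1}l$ satisfies $\delta^{1/2}f=\overline f$. This says that $f$ is localized in $y>0$, and $f-\overline f=l$.
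\end{proof}

\begin{proposition}\label{cone}
The semigroup $e^{-tH}$, $t\geq0$, preserves $\mathcal{P}$.
\end{proposition}

\begin{proof}
By proposition \ref{approx} it suffices to treat $H_\eps$ with the choice (II). Then $\nu_\eps$ is finite. Expanding the square in \eqref{Veps} gives $H_\eps=A-R$ as forms, where
\[
A:=H_0+V^++V^-+\kappa\,,\qquad\kappa:=\int\dd\nu_\eps\int w_\eps\,\dd y\,,\qquad R[\Phi,\Psi]:=\langle\Phi,Y\Psi\rangle+\langle Y\Phi,\Psi\rangle\,,
\]
and
\[
V^\pm[\Psi]:=\int\dd\nu_\eps\int_{\pm y>0}w_\eps\,\|T(\beta k_y^\eps)\Psi\|^2\dd y\,,\qquad Y\Psi:=\int\dd\nu_\eps\int w_\eps\,T(\beta k^\eps_y)\Psi\,\dd y\,.
\]

For $y>0$ the vector $k^\eps_y$ is localized to the right of the origin. By \eqref{shift}, the closed form $V^+$ is then invariant under the unitaries of $\M'$, so $e^{-tV^+}\in\M$. Also $V^-=JV^+J$, because $k^\eps_{-y}=\overline{k^\eps_y}$. Thus $e^{-tV^+}e^{-tV^-}$ preserves $\mathcal{P}$. The Trotter formula holds for the form sum of any two nonnegative self-adjoint operators whose form domains have dense intersection \cite[Theorem S.21]{RS1}. It shows that $e^{-tA}$ preserves $\mathcal{P}$, and so does $(A+\mu)^{-1}$ for $\mu>0$.

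Next, $y\mapsto k_y^\eps\in\mathfrak{h}$ is bounded and analytic in the upper half-plane, and $k^\eps_{i/\eps}$ is real. The weight $w_\eps$ is $\pi/\eps$ times the Poisson kernel at $i/\eps$. Let $\Xi$ be one of the generators of $\mathcal{P}$ appearing in lemma \ref{creation}, and let $\Psi\in\mathcal{P}$ belong to the form domain of $A$. Then
\[
\langle\Xi,Y\Psi\rangle=\frac\pi\eps\int\dd\nu_\eps(\beta)\,\big\langle e^{\beta a^*(k^\eps_{i/\eps})}\Xi,\Psi\big\rangle\geq0\,.
\]
By self-duality $Y\Psi\in\mathcal{P}$. Hence $R[\Phi,\Psi]\geq0$ for all $\Phi,\Psi\in\mathcal{P}$ in the form domain.

Finally, $|R[\Psi]|\leq2\sqrt\kappa\,\|\Psi\|A[\Psi]^{1/2}\leq\frac12(A+\mu)[\Psi]$ for $\mu\geq4\kappa$. The Neumann series for $(A+\mu-R)^{-1}$ therefore converges. By self-duality and induction, each of its terms preserves $\mathcal{P}$. So $(H_\eps+\mu)^{-1}$ preserves $\mathcal{P}$ for large $\mu$, and the same follows for $e^{-tH_\eps}$.
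\end{proof}

\begin{proposition}\label{wedge}
For $s\leq0$ we have $\alpha_s(\M)\subset\M$.
\end{proposition}

\begin{proof}
The operator $e^{sH}$ preserves $\mathcal{P}$ and fixes $\Omega$. By \eqref{continuation} and the order isomorphism, there is a positive unital map $\vartheta:\M\to\M$ with
\[
\vartheta(A)\Omega=e^{isH}A\Omega\,.
\]
Writing $\varpi$ for the vacuum state, we get
\begin{equation}\label{isometry}
\varpi(\vartheta(A)\vartheta(B))=\varpi(AB)=\varpi(\vartheta(AB))\,.
\end{equation}
For $A=A^*$, Kadison's inequality gives $\vartheta(A^2)\geq\vartheta(A)^2$. Since $\varpi$ is faithful, \eqref{isometry} turns this into an equality. Thus $\vartheta$ is a Jordan homomorphism. There is then a central projection $E$ of $\vartheta(\M)''$ such that $\vartheta(\cdot)(1-E)$ is a homomorphism and $\vartheta(\cdot)E$ is an antihomomorphism \cite[Section 3.2.1]{BR}.

By \eqref{isometry} the functional $\varpi(\vartheta(\cdot)E)$ is a trace. It is dominated by $\varpi$, so it is normal, and it vanishes because $\M$ is of type III. Hence $E=0$ and $\vartheta$ is multiplicative. It follows that $\vartheta(A)e^{isH}B\Omega=e^{isH}AB\Omega$ for all $B\in\M$, which means that $\vartheta(A)=\alpha_s(A)$.
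\end{proof}

Translating in $s$ and $y$ we obtain:
\begin{equation}\label{wedgeloc}
\begin{gathered}
\alpha_s(W(f))\text{ and }\alpha_{s'}(W(f'))\text{ commute whenever }s\leq s'\,,\\
f\text{ is localized in }y>a\,,\quad f'\text{ is localized in }y<a\,.
\end{gathered}
\end{equation}
This is causality along the boundary.

\subsection{Propagation in the bulk}

To include the direction $z$ we use the fact that the bulk equation is linear. Put $h_D:=K_D/p$.

\begin{lemma}\label{transfer}
Let $f=p^{-1/2}\psi v$, with $v\in C_c^\infty(0,\infty)$ and with $\psi$ rapidly decreasing and $O(p^4)$ at the origin. Fix $s\in\R$ and define
\[
f_\tau:=e^{i(s-\tau)h_D}f\,,\qquad g_\tau:=(ip)^{-1}\,\partial_zf_\tau|_{z=0}\;e\,.
\]
Suppose that a bounded operator $B$ commutes with $W(f_0)$, and with $\alpha_\tau(W(rg_\tau))$ for all real $r$ and all $\tau$ between $0$ and $s$. Then $B$ commutes with $\alpha_s(W(f))$.
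\end{lemma}

\begin{proof}
The vector $f_\tau$ has no component along $e$, so $W(f_\tau)$ leaves $V$ invariant (see the remark after lemma \ref{Bbound}). Hence, as forms,
\[
W(f_\tau)^*HW(f_\tau)=H+\varphi(ih_0f_\tau)+\text{a real constant}\,.
\]
By \eqref{KKD}, $ih_0f_\tau=ih_Df_\tau+g_\tau$. The assumptions on $\psi$ and the bound $\langle e,K^{-1}e\rangle=m^{-2}$ show that these three vectors are continuous in $\tau$ for the graph norm of $h_0^{-1/2}$. The corresponding fields are therefore $H^{1/2}$-bounded, and $W(f_\tau)$ preserves $\mathrm{Dom}\,H$.

It follows that $X_\tau:=\alpha_\tau(W(f_\tau))$ satisfies, on $\mathrm{Dom}\,H$,
\[
\partial_\tau X_\tau^*=-i\big(\alpha_\tau(\varphi(g_\tau))+c_\tau\big)X_\tau^*\,,\qquad c_\tau\in\R\,.
\]
Since $B$ commutes with the self-adjoint operator in parentheses, $\langle X_\tau^*\Phi,BX_\tau^*\Psi\rangle$ is constant for $\Phi,\Psi\in\mathrm{Dom}\,H$. Thus $X_sBX_s^*=X_0BX_0^*=B$.
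\end{proof}

\begin{proof}[Proof of theorem \ref{thm:causal}]
If $s=s'$ then $Z\cap Z'=\emptyset$, and the claim follows from the canonical commutation relations. So we may assume $s<s'=0$. Put
\[
a:=\inf I\,,\quad a':=\sup I'\,,\quad d:=\mathrm{dist}(Z,Z')\,,\quad d_0:=\inf Z\,,\quad d_0':=\inf Z'\,.
\]
Spacelike separation gives
\begin{equation}\label{separation}
a'-a\leq\frac{d^2}{4|s|}\,,\qquad\text{and clearly}\quad d\leq d_0+d_0'\,.
\end{equation}
Take $f=p^{-1/2}\psi v$ and $f'=p^{-1/2}\psi'v'$ as in \eqref{test}. Multiply $\psi$ by $(-ip/(\eps-ip))^4$ and $\psi'$ by the conjugate factor. This preserves their localization in $y>a$ and $y<a'$, and the factors can be removed by letting $\eps\to0$. We may therefore assume that lemma \ref{transfer} applies to each of $f,f'$ that is a bulk vector.

For $\tau<0$ and $\im p>0$ we have $e^{i\tau K_D/p}=e^{-\zeta K_D}$, with $\zeta=i|\tau|/p$ and $\re\zeta^{-1}=\im p/|\tau|$. For bulk functions $v,v'$ the Davies--Gaffney estimate \cite{CS} gives
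\begin{equation}\label{DG}
|\langle v',e^{-\zeta K_D}v\rangle|\leq e^{-\frac{d^2}{4}\re\zeta^{-1}}\|v\|\,\|v'\|\,,\qquad\re\zeta>0\,,
\end{equation}
and the explicit Dirichlet heat kernel gives
\[
\big|\partial_z(e^{-\zeta K_D}v)(0)\big|\leq C|\zeta|^{-3/2}e^{-\frac{d_0^2}{4}\re\zeta^{-1}}\,.
\]
Both quantities are analytic in $p$ and real for imaginary $p$. We draw two conclusions when $f$ is a bulk vector. First, the scalar function $p^{-1/2}\psi\,\langle v',e^{isK_D/p}v\rangle$ is localized in $y>a+d^2/(4|s|)$. By \eqref{separation}, $W(f_0)$ then commutes with $W(f')$; this is trivial if $v'=e$. Second, for $s<\tau<0$ the boundary vector $g_\tau$ is localized in
\[
y>a_\tau:=a+\frac{d_0^2}{4|s-\tau|}\,.
\]
By lemma \ref{transfer} it now suffices to prove that $W(f')$ commutes with $B:=\alpha_\tau(W(g))$, for any boundary vector $g$ localized in $y>a_\tau$. If $f$ is itself a boundary vector, then $d_0=0$, and the statement to be proved is the same with $\tau=s$ and $a_s=a$.

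If $v'=e$, then $d\leq d_0$. Hence $a_\tau\geq a'$ and \eqref{wedgeloc} applies.

If $f'$ is a bulk vector, apply lemma \ref{transfer} to $f'$, starting from the null plane $\tau$ and evolving for a time $|\tau|$. On that plane $B$ commutes with all bulk Weyl operators. The boundary terms are $\alpha_{\tau'}(W(rg'))$ with $\tau<\tau'<0$, where, by complex conjugation of the estimates above, $g'$ is localized in $y<a'-d_0'^2/(4|\tau'|)$. Since $|s-\tau|+|\tau'|\leq|s|$, the Cauchy--Schwarz inequality and \eqref{separation} give
\[
a'-a\leq\frac{(d_0+d_0')^2}{4|s|}\leq(a_\tau-a)+\frac{d_0'^2}{4|\tau'|}\,.
\]
So $B$ commutes with these terms by \eqref{wedgeloc}, and the proof is complete.
\end{proof}

\section{Scattering}\label{scattering}

\subsection{The dissipation estimate}

For an operator $A$ commuting with $P$, let $\mathcal{E}_\Lambda(A)$ be the joint spectral subspace on which $A\leq\Lambda$ and $P\leq\Lambda$. The central estimate of the paper says that a state of bounded energy spends a finite time on the boundary.

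\begin{proposition}\label{dissipation}
Let $A$ be $H_0$, $H$ or $H_\perp$. For each $\Lambda>0$ there is a constant $C_\Lambda$ such that
\begin{equation}\label{main}
\int_\R(G+V)[e^{-isA}\Psi]\,\dd s\leq C_\Lambda\|\Psi\|^2\,,\qquad\Psi\in\mathcal{E}_\Lambda(A)\,.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{sigma} and the inequality $2\sqrt K\leq p+K/p$,
\begin{equation}\label{soft}
\dd\Gamma(\sigma(K))\leq C(H_0+P)\,.
\end{equation}

\medskip
\noindent\emph{i) The free evolution.} From \eqref{smoothing} we get $\int G[e^{-isH_0}\Psi]\dd s=2\pi\,\dd\Gamma(\sigma(K))[\Psi]$, which is controlled by \eqref{soft}. Moreover
\[
\|(p+h_0)^{-1/2}k_y\|^2=\frac18\int\sigma(\lambda)\lambda^{-1/2}\dd\lambda<\infty\,.
\]
Hence $q^+(y)$ is bounded on $\mathcal{E}_\Lambda(H_0)$, uniformly in $y$, and it leaves this space invariant. Summing the exponential series gives $\|B_\beta(y)\Psi\|\leq C_\Lambda|\beta|\,\|q^+(y)\Psi\|$ there. Therefore
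\begin{equation}\label{VG}
V\leq C_\Lambda G\quad\text{on }\mathcal{E}_\Lambda(H_0)\,,
\end{equation}
and \eqref{main} follows for $A=H_0$.

\medskip
\noindent\emph{ii) Regularization.} Use the choice (I) of section \ref{regularizations}, and let $A_\eps$ be $H_\eps$ or $H_{\eps,\perp}$. It suffices to prove \eqref{main} for $A_\eps$ and $V_\eps$, uniformly in $\eps$. Indeed, take a continuous function $0\leq\theta\leq1$, equal to $1$ on $[0,\Lambda]$ and to $0$ beyond $2\Lambda$. For $\Psi\in\mathcal{E}_\Lambda(A)$ the vectors $e^{-isA_\eps}\theta(A_\eps)\Psi\in\mathcal{E}_{2\Lambda}(A_\eps)$ converge to $e^{-isA}\Psi$, with bounded $H_0$. Proposition \ref{approx} and Fatou's lemma then give \eqref{main}.

From now on we work in the subspace $P\leq\Lambda$. It contains at most $\Lambda/\eps$ quanta with $p\geq\eps$. On it $V_\eps$ is a bounded operator, given by a Wick ordered polynomial in the boundary operators $a_e(p)$ and $a_e^*(p)$.

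\medskip
\noindent\emph{iii) The field equation.} Let $\Psi\in\mathcal{E}_\Lambda(A_\eps)$ be a unit vector and put $\Psi_s:=e^{-isA_\eps}\Psi$. Define
\begin{align*}
v(s,p)&:=\sqrt p\;e^{isH_\eps}a(p)\Psi_s\in\mathfrak{k}\otimes\F\,,\\
\xi(s,p)&:=p^{-1}\langle e,v(s,p)\rangle\in\F\,,\\
\eta(s,p)&:=\sqrt p\;e^{isH_\eps}[a_e(p),V_\eps]\Psi_s\in\F\,.
\end{align*}
They vanish for $p>\Lambda$ and are bounded in $L^2(\dd p)$ uniformly in $s$. In particular
\[
\int\|v\|^2\dd p=P[\Psi]\leq\Lambda\,,\qquad\int\|\xi\|^2\dd p=G[\Psi_s]\,.
\]
If $A_\eps=H_\eps$, Duhamel's formula shows that $v$ is a mild solution of
\begin{equation}\label{heis}
i\partial_sv=h_0v+e\otimes\eta\,.
\end{equation}
If $A_\eps=H_{\eps,\perp}$, the Schr\"odinger equation for $\Psi_s$ has the additional term $-\Pi_1V_\eps\Psi_s$. Its contribution to \eqref{heis} lies in $\mathfrak{h}\otimes\Omega$, a subspace to which $v$ is orthogonal. So \eqref{heis} holds after removing the vacuum component of $\eta$, and this does not change $\langle\xi,\eta\rangle$.

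In both cases $\langle\xi,\eta\rangle=\langle a_e(p)\Psi_s,[a_e(p),V_\eps]\Psi_s\rangle$. We claim that
\begin{equation}\label{two}
\re\int\langle\xi,\eta\rangle\,\dd p\geq\frac c2\,V_\eps[\Psi_s]\,,\qquad\im\int p\,\langle\xi,\eta\rangle\,\dd p=0\,.
\end{equation}
The operation $V_\eps\mapsto\int a_e^*(p)[a_e(p),V_\eps]\dd p+\text{h.c.}$ multiplies each Wick monomial by its degree. It therefore produces $\partial_rV_\eps^{(r)}|_{r=1}$, where $V_\eps^{(r)}$ is \eqref{Veps} with $\beta$ replaced by $r\beta$ in the integrand. By \eqref{scaling}, $V_\eps^{(r)}\leq r^cV_\eps$ for $r<1$, so this derivative is at least $cV_\eps$. The second integral in \eqref{two} equals
\[
\langle\Psi_s,P_eV_\eps\Psi_s\rangle-\int p\,V_\eps[a_e(p)\Psi_s]\,\dd p\,,\qquad P_e:=\dd\Gamma(p|e\rangle\langle e|)\,.
\]
It is real because $P_e$ commutes with $V_\eps$.

\medskip
\noindent\emph{iv) Passage to frequencies.} Choose a real Schwartz function $\chi$ with $\chi(0)=1$ and Fourier transform supported in $[-1,1]$. For $T\geq1$ put $\chi_T(s):=\chi(s/T)$. Multiply \eqref{heis} by $\chi_T$ and solve from $s=-\infty$. Let $\widehat\xi$ and $\widehat\eta$ be the unitary Fourier transforms of $\chi_T\xi$ and $\chi_T\eta$, with kernel $e^{i\omega s}$. With $\lambda:=p\omega$ we obtain
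\begin{equation}\label{freq}
\widehat\xi=-D(\lambda)\,\widehat\eta+\widehat\xi_0\,,
\end{equation}
where $\widehat\xi_0$ is the Fourier transform of
\[
\xi_0(s,p):=\frac1p\int_{-\infty}^s\chi_T'(s')\,\big\langle e,e^{-i(s-s')K/p}v(s',p)\big\rangle\,\dd s'\,.
\]
Minkowski's inequality, \eqref{smoothing} and \eqref{soft} give
\[
\|\xi_0\|^2_{L^2(\dd s\,\dd p)}\leq2\pi\|\chi'\|_1^2\,\sup_{s}\,\dd\Gamma(\sigma(K))[\Psi_{s}]\leq C\Lambda\,.
\]
For $\lambda<0$ we have $\widehat\xi_0=-i\langle e,(K-\lambda)^{-1}\widehat{\chi_T'v}\rangle$, and so $\|\widehat\xi_0\|\leq|\lambda|^{-1}\|\widehat{\chi'_Tv}\|$. Also $\|\chi_T'v\|_{L^2}^2\leq C\Lambda/T$. Let
\[
\Sigma:=\{(\omega,p):\ \omega\leq\Lambda+1\,,\ 0<p\leq\Lambda\}\,.
\]
Treating separately the regions $\lambda<-1$ and $-1\leq\lambda\leq\Lambda(\Lambda+1)$, we find
\begin{equation}\label{X0}
X_0:=\int_\Sigma(1+|\lambda|)\,\|\widehat\xi_0\|^2\,\dd\omega\,\dd p\leq C_\Lambda\,,
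\end{equation}
uniformly in $T$ and $\eps$.

The frequencies of $v$ are differences of an initial energy, which is at most $\Lambda$, and a final energy, which is nonnegative. Hence $\widehat\xi$ is supported in $\Sigma$. By \eqref{freq}, \eqref{X0} and the fact that $\widehat\eta\in L^2$, the quantity
\[
X:=\int(1+|\lambda|)\,\|\widehat\xi\|^2\,\dd\omega\,\dd p
\]
is finite.

\medskip
\noindent\emph{v) The multiplier.} Put $\varkappa:=2\sqrt2(\Lambda+1)/m$ and $\mu:=(1+i\varkappa p)D(\lambda)^{-1}$. By \eqref{D},
\[
\re\mu=\begin{cases}m^2+|\lambda|+\sqrt{|\lambda|}\,,&\lambda\leq0\,,\\ m^2-\lambda+\varkappa p\sqrt\lambda\,,&\lambda>0\,.\end{cases}
\]
For $0<\lambda\leq m^2/2$ this is at least $m^2/2$. For $\lambda>m^2/2$ we use that $p\geq\lambda/(\Lambda+1)$ on $\Sigma$, which gives $\varkappa p\sqrt\lambda\geq2\lambda$. Thus on $\Sigma$
\[
\re\mu\geq c_1(1+|\lambda|)\,,\qquad|\mu|\leq C_1(1+|\lambda|)\,,
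\]
with positive constants depending only on $m$ and $\Lambda$.

Write \eqref{freq} as $\mu\widehat\xi+(1+i\varkappa p)\widehat\eta=\mu\widehat\xi_0$. Take the scalar product with $\widehat\xi$, integrate, and keep the real part. By Plancherel's theorem and \eqref{two},
\[
c_1X+\frac c2\int\chi_T^2\,V_\eps[\Psi_s]\,\dd s\leq C_1X^{1/2}X_0^{1/2}\,.
\]
Since $X\geq\int\chi_T^2\,G[\Psi_s]\dd s$, we conclude that $\int\chi_T^2\,(G+V_\eps)[\Psi_s]\dd s\leq C_\Lambda$, uniformly in $T$ and $\eps$. Letting $T\to\infty$ finishes the proof.
\end{proof}

\subsection{Completeness}

\begin{proof}[Proof of theorem \ref{thm:AC}]
Let $(A,B)$ be $(H,H_0)$ or $(H_0,H)$. Take $\Psi\in\mathcal{E}_\Lambda(B)$ and $\Phi\in\mathcal{E}_{\Lambda'}(A)$ with $\Lambda'\geq\Lambda$, and put $\Psi_s:=e^{-isB}\Psi$ and $\Phi_s:=e^{-isA}\Phi$. Using \eqref{VG} for the free one, both are continuous curves in $\mathcal{Q}$, and
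\[
|\partial_s\langle\Phi_s,\Psi_s\rangle|=|V[\Phi_s,\Psi_s]|\leq V[\Phi_s]^{1/2}\,V[\Psi_s]^{1/2}\,.
\]
By proposition \ref{dissipation},
\[
\big|\langle\Phi_{s_2},\Psi_{s_2}\rangle-\langle\Phi_{s_1},\Psi_{s_1}\rangle\big|\leq C_{\Lambda'}\|\Phi\|\Big(\int_{s_1}^{s_2}V[\Psi_s]\,\dd s\Big)^{1/2}\,.
\]
Hence $\mathbf{1}(A\leq\Lambda')e^{isA}\Psi_s$ converges in norm as $s\to\pm\infty$.

The quantity $A[\Psi_s]$ is bounded in $s$, by \eqref{VG} in the first case and by $H_0\leq H$ in the second. The component of $\Psi_s$ with $A>\Lambda'$ therefore has squared norm at most $C/\Lambda'$. So $e^{isA}e^{-isB}\Psi$ converges.

The vectors $\Psi$ considered are dense. The strong limits thus exist in both directions, and they are inverse isometries. They intertwine $H_0$ and $H$. They commute with $P$, and also with the boosts, because \eqref{boost} holds for both $H$ and $H_0$.
\end{proof}

\subsection{Particle production}

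\begin{proof}[Proof of theorem \ref{thm:prod}]
Suppose that $S\F_1\subset\F_1$, that is, $M_-\F_1\subset M_+\F_1$. Since $JM_+J=M_-$, these two subspaces coincide. Call this space $\mathcal{H}_1$; it reduces $H$ and $P$. We will show that $\mathcal{H}_1=\F_1$ and reach a contradiction.

\medskip
\noindent\emph{i) $\F_1\subset\mathcal{H}_1$.} For $\psi\in\F_1$ put $\gamma\psi(p):=p^{-1/2}\langle e,\psi(p)\rangle$. Then
\begin{equation}\label{Vone}
V[\psi]=\tfrac12\Big(\int\beta^2\dd\nu\Big)\|\gamma\psi\|^2\,,\qquad\|\gamma\psi\|^2=G[\psi]\,.
\end{equation}
Hence there is a linear map $L:\mathcal{Q}\to L^2(\dd p)$ with $V[\psi,\Phi]=\langle\gamma\psi,L\Phi\rangle$ and $\|L\Phi\|^2\leq CV[\Phi]$.

Let $\Phi\in\mathcal{E}_\Lambda(H)$ be orthogonal to $\mathcal{H}_1$. Put $\Phi_s:=e^{-isH}\Phi$ and $\psi_s:=e^{-isH_0}\psi$. By proposition \ref{dissipation}, $L\Phi_s$ belongs to $L^2(\dd s\,\dd p)$. Its frequencies lie in $[0,\Lambda]$. The function $\langle\psi_s,\Phi_s\rangle$ tends to $\langle M_\pm\psi,\Phi\rangle=0$ at both ends, and its derivative is $-i\langle\gamma\psi_s,L\Phi_s\rangle$. Therefore
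\[
\int\langle\gamma\psi_s,L\Phi_s\rangle\,\dd s=0\,.
\]
In the spectral representation of $K$ in which $e$ is the constant function $1$,
\[
\gamma\psi_s(p)=p^{-1/2}\int_0^\infty\sigma(\lambda)\,\psi(p,\lambda)\,e^{-is\lambda/p}\,\dd\lambda\,.
\]
Since $\sigma>0$, these functions, for $\psi\in C_c^\infty((0,\infty)^2)$, are dense among the $L^2$ functions of positive frequency. So $L\Phi_s=0$, and $\langle\psi_s,\Phi_s\rangle$ is identically zero. Thus $\Phi\perp\F_1$. Such vectors $\Phi$ are dense in $\mathcal{H}_1^\perp$, which proves the inclusion.

\medskip
\noindent\emph{ii) $\mathcal{H}_1\subset\F_1$.} By i), the space $(\F_0\oplus\mathcal{H}_1)^\perp$ is contained in $\F_{\geq2}$. It reduces $H$, so it also reduces the restricted form, and hence $H_\perp$. Its complement in $\F_{\geq2}$ is $\mathcal{L}:=\mathcal{H}_1\ominus\F_1$, which is therefore invariant under $e^{-isH_\perp}$.

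The isometry $M_\perp:=\operatorname*{s-lim}_{s\to\infty}e^{isH}e^{-isH_\perp}$ exists on $\F_{\geq2}$. To see this, repeat the proof of theorem \ref{thm:AC} with $(A,B)=(H,H_\perp)$. Now $H[\Psi_s]$ is constant, and by \eqref{Vone}
\[
|\partial_s\langle\Phi_s,\Psi_s\rangle|=|V[\Pi_1\Phi_s,\Psi_s]|\leq C\,G[\Phi_s]^{1/2}\,V[\Psi_s]^{1/2}\,.
\]
If $\Psi\in\mathcal{L}$, then $M_\perp\Psi\in\mathcal{H}_1$ by invariance. On the other hand, for all $\psi\in\F_1$,
\[
\langle M_+\psi,M_\perp\Psi\rangle=\lim_{s\to\infty}\langle e^{-isH_0}\psi,e^{-isH_\perp}\Psi\rangle=0\,.
\]
Hence $M_\perp\Psi=0$, and $\mathcal{L}=\{0\}$.

\medskip
\noindent\emph{iii) Conclusion.} We have shown that $\F_1$ reduces $H$. Thus $V[\psi,\Phi]=0$ for all $\psi\in\mathcal{D}\cap\F_1$ and $\Phi\in\mathcal{D}\cap\F_3$. However, \eqref{V} gives
\[
V[\psi,\Phi]=\frac16\Big(\int\beta^4\dd\nu\Big)\int\big\langle q^+(y)\psi,\,q^+(y)^3\Phi\big\rangle\,\dd y\,.
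\]
This is positive if the boundary components of $\psi$ and $\Phi$ are nonnegative and their total momenta overlap.
\end{proof}

\subsection{Factorization of the Fock space}

The splitting $\mathfrak{k}=\mathbb{C}e\oplus L^2(\R_+)$ gives
\[
\F=\F_{\mathrm{boundary}}\otimes\F_{\mathrm{bulk}}\,.
\]
This does not conflict with \cite{BJMV}. The obstruction found there comes from the square root of the spatial operator in the equal-time scalar product, and that square root is absent on a null plane. The boundary is thus a subsystem on each null plane. The next result shows that it nevertheless contributes no states of its own.

\begin{corollary}\label{nobdy}
Let $H_D:=\dd\Gamma(h_D)$ on $\F_{\mathrm{bulk}}$. For every $\Psi\in\F$ there are unique $\Phi_\pm\in\F_{\mathrm{bulk}}$ such that
\[
\lim_{s\to\pm\infty}\big\|e^{-isH}\Psi-\Omega_{\mathrm{boundary}}\otimes e^{-isH_D}\Phi_\pm\big\|=0\,.
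\]
The maps $\Psi\mapsto\Phi_\pm$ are unitary.
\end{corollary}

\begin{proof}
The resolvents of $K$ and $0\oplus K_D$ differ by an operator of finite rank, and $K$ and $K_D$ are purely absolutely continuous. By the Kuroda--Birman theorem \cite[Theorem XI.9]{RS3}, the wave operators $\operatorname*{s-lim}e^{i\tau K}e^{-i\tau K_D}$ exist and map $L^2(\R_+)$ unitarily onto $\mathfrak{k}$. Put $\tau=s/p$, take second quantizations, and compose with $M_\pm$.
\end{proof}

In the far past and the far future, then, the boundary is in its vacuum and the state consists of free massless quanta reflected by a Dirichlet wall. In particular the squared mass $HP$ is purely absolutely continuous on $\Omega^\perp$.

\section{A model in four dimensions}\label{four}

Replace the half-line by the plane with a slit, $\mathcal{X}:=\{(r,\theta):r>0,\ 0<\theta<2\pi\}$, and let $K_D$ be the Dirichlet Laplacian of $\mathcal{X}$. This describes a massless field in $3+1$ dimensions outside a reflecting half-plane. On the functions
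\[
(\pi r)^{-1/2}\,u(r)\sin(\theta/2)\,,\qquad u\in L^2(\R_+)\,,
\]
$K_D$ acts as $-\partial_r^2$ with the condition $u(0)=0$. Let $\mathfrak{k}:=\mathbb{C}e\oplus L^2(\mathcal{X})$. Define $K$ as in section \ref{classical} on this sector together with $e$, and as $K_D$ on the remaining angular sectors. The edge of the half-plane then carries a field $q$ with potential \eqref{potential}, and $\phi\sim(\pi r)^{-1/2}q\sin(\theta/2)$ near the edge. We define $H$ by \eqref{V} as before. The local algebras are also defined as before, with the edge in the role of the point $z=0$, and $|z-z'|$ stands for the geodesic distance in $\mathcal{X}$.

\begin{corollary}
Proposition \ref{construction}, theorems \ref{thm:causal}--\ref{thm:prod} and corollary \ref{nobdy} hold for this $3+1$ dimensional model, with the Poincar\'e group of the edge.
\end{corollary}

\begin{proof}
The dynamics is the tensor product of the one already studied and the free dynamics of the remaining angular sectors. This gives \eqref{wedgeloc} and all the statements except theorem \ref{thm:causal}. In the proof of that theorem, let $d_0$ and $d_0'$ be the distances of $Z$ and $Z'$ from the edge. Then $d\leq d_0+d_0'$, as one sees from paths through the edge. The estimate \eqref{DG} holds on $\mathcal{X}$ with the geodesic distance. In \eqref{KKD} and in $g_\tau$, the normal derivative is replaced by $u'(0)$, where $u$ is the radial profile in the sector above. The profile of $v$ is supported in $r\geq d_0$ and evolves with the half-line heat kernel. The rest of the proof is unchanged.
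\end{proof}

\section{Conclusions}\label{conclusions}

We have constructed a family of interacting quantum field theories with a dynamical boundary. They are causal, they are Poincar\'e covariant along the boundary, they produce particles, and they are asymptotically complete. No ultraviolet, infrared or volume cutoff remains, and neither the energy nor the strength of the potential is restricted. For these models the question raised in \cite{BJMV} has a definite answer. The boundary is a tensor factor on each null plane, but the Hilbert space is exactly the Fock space of the incoming bulk quanta, and also that of the outgoing ones.

The scope of the results should be kept in mind. The interaction lives on the boundary, and the proof of completeness relies on the loss of energy to the bulk. It does not apply to an isolated two dimensional theory. Condition \eqref{scaling} excludes polynomial potentials and the pure sinh-Gordon potential. Finally, the theory is defined by canonical quantization on a null plane, and we have not identified it with a Euclidean or equal-time construction. The analysis of \cite{Burkardt} suggests that such an identification involves a finite renormalization of the measure $\nu$.

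\appendix

\section{The interaction as a quadratic form}

\subsection{Closedness and a core}\label{domain}

We will use the elementary identity
\begin{equation}\label{minint}
\int_{(0,\ell)^n}\min_ip_i\;\prod_{i=1}^n\frac{\dd p_i}{p_i}=\ell\,n!\,.
\end{equation}

\begin{lemma}\label{Bbound}
Let $G[\Psi]<\infty$, and let $\beta\in\mathbb{C}$ with $t:=|\beta|^2/4\pi<1$. The series $\Pi_jB_\beta\Psi=\sum_{n\geq1}\frac{\beta^n}{n!}\Pi_jq^+(\cdot)^n\Psi$ converges in $L^2(\dd y;\F)$, and
\[
\|\Pi_jB_\beta\Psi\|^2\leq2\pi\,t\,(j+1)(1-t)^{-j-2}\,G[\Psi]\,.
\]
\end{lemma}

\begin{proof}
Let $\psi(p_1,\dots,p_n)\in\F_j$ be the component of $\Pi_{n+j}\Psi$ along $e$ in its first $n$ arguments. Then $\int\|\psi\|^2\sum_ip_i^{-1}\leq G[\Pi_{n+j}\Psi]$, and
\[
\Pi_jq^+(y)^n\Psi=\sqrt{\frac{(n+j)!}{j!}}\int\psi\;e^{-iy\sum p_i}\prod_i\frac{\dd p_i}{\sqrt{4\pi p_i}}\,.
\]
Apply Plancherel's theorem in $y$, and the Cauchy--Schwarz inequality at fixed $\sum p_i$. This gives
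\[
\|\Pi_jq^+(\cdot)^n\Psi\|^2\leq2\pi\,\frac{(n+j)!}{j!\,(4\pi)^n}\,c_n\,G[\Pi_{n+j}\Psi]\,,\qquad c_n:=\int\frac{\delta(1-\sum p_i)}{\sum p_i^{-1}}\prod_i\frac{\dd p_i}{p_i}\,,
\]
where scale invariance was used to set the total momentum equal to $1$. We have $c_1=1$. For $n\geq2$, restrict by symmetry to the region where $p_n$ is the largest variable. There $p_n\geq1/n$ and $(\sum p_i^{-1})^{-1}\leq\min_{i<n}p_i$, so \eqref{minint} gives $c_n\leq n\cdot n!$.

The $n$-th term of the series therefore has squared norm at most $2\pi n\binom{n+j}{n}t^nG[\Pi_{n+j}\Psi]$. The lemma follows from the Cauchy--Schwarz inequality in $n$ and the identity $\sum_nn\binom{n+j}{n}t^n=t(j+1)(1-t)^{-j-2}$.
\end{proof}

The same proof works if $j$ counts boundary quanta only and $\F_{\mathrm{bulk}}$ is a spectator. Both ways of summing the components give the same value of $V$. Hence $V$ is invariant under the unitaries of $\F_{\mathrm{bulk}}$.

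\begin{proof}[Proof of the first sentence of proposition \ref{construction}]
By lemma \ref{Bbound}, $V$ is a sum of nonnegative forms, each bounded relative to $H_0$. So $H_0+V$ is closed on $\mathcal{Q}$. On vectors with at most $n$ particles, $V\leq C_nG$. The closure $\mathcal{Q}_0$ of $\mathcal{D}$ in $\mathcal{Q}$ therefore contains every finite-particle vector in the form domain of $H_0$. We must show that each $\Psi\in\mathcal{Q}$ belongs to $\mathcal{Q}_0$.

For $\re\zeta\geq0$ let $\Xi(\zeta)$ be the function $(\beta,y)\mapsto B_{e^{-\zeta}\beta}(y)\Psi$. Norms below are taken in $L^2(\dd\nu\,\dd y;\F)$. Since $B_\beta e^{-\zeta N}=e^{-\zeta N}B_{e^{-\zeta}\beta}$, we have
\[
V[e^{-\zeta N}\Psi]=\|e^{-\zeta N}\Xi(\zeta)\|^2\,.
\]
For real $\zeta\geq0$, condition \eqref{scaling} gives $\|\Xi(\zeta)\|^2\leq V[\Psi]$. Fix $\rho>0$ with $\rho^2<1-b^2/4\pi$. By lemma \ref{Bbound}, $\rho^N\Xi(\zeta)$ is bounded and analytic for $\re\zeta\geq0$.

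Apply the three lines theorem, in the variable $\log\zeta$, to
\[
\mathbf{1}(N\leq n)\,\rho^{\mp(2i/\pi)N\log\zeta}\,\Xi(\zeta)\qquad\text{on the sectors }\ 0\leq\pm\arg\zeta\leq\pi/2\,,
\]
and let $n\to\infty$. We obtain $\|\rho^{2|\arg\zeta|N/\pi}\,\Xi(\zeta)\|\leq C$. Consequently $e^{-\zeta N}\Psi$ is bounded in $\mathcal{Q}$ on the connected open set
\[
\re\zeta>\frac2\pi\,|\arg\zeta|\,\log\frac1\rho\,,
\]
which contains the positive real axis. It is analytic there as an $\F$-valued function, and hence also as a $\mathcal{Q}$-valued function.

Lemma \ref{Bbound} also gives $V[\Pi_n\Psi]\leq C\rho^{-2n}$. For large $\re\zeta$ the series $\sum_ne^{-\zeta n}\Pi_n\Psi$ therefore converges in $\mathcal{Q}$, so $e^{-\zeta N}\Psi\in\mathcal{Q}_0$. By analytic continuation this holds for all $\zeta>0$. As $\zeta\downarrow0$ these vectors remain bounded in $\mathcal{Q}$ and converge to $\Psi$ in $\F$. They thus converge weakly in $\mathcal{Q}$, and $\Psi\in\mathcal{Q}_0$.
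\end{proof}

\subsection{Removal of the regularizations}\label{approximation}

\begin{proof}[Proof of proposition \ref{approx}]
For both choices write $k^\eps_y(p)=(4\pi p)^{-1/2}\phi_\eps(p,y)\,e$. Then $|\phi_\eps|\leq1$, and $\phi_\eps(p,y)\to e^{ipy}$ for $y\neq0$. As a function of $y$, $\phi_\eps(p,y)$ is the Fourier transform of a finite measure supported in $[p,\infty)$.

\medskip
\noindent\emph{i) Convergence on the core.} Let $f\in C_c^\infty(0,\infty)\otimes\mathfrak{k}$. Then $\langle k_y^\eps,f\rangle\to\langle k_y,f\rangle$ for $y\neq0$, and
\[
|\langle k_y^\eps,f\rangle|\leq\frac{C}{1+|y|}
\]
for all small $\eps$. For (II) this follows by integrating by parts in $p$, since $|u\,\partial_u(e^{-iu}F_\eps(u))|\leq2$. For $\Psi\in\mathcal{D}$, the vector $(T(\beta k_y^\eps)-1)\Psi$ is a finite combination of fixed vectors, with coefficients that are nonempty products of numbers $\beta\langle k^\eps_y,f\rangle$. Dominated convergence gives $V_\eps[\Psi]\to V[\Psi]$.

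\medskip
\noindent\emph{ii) Lower semicontinuity.} Let $\Psi_\eps\to\Psi$ weakly, with $G[\Psi_\eps]$ bounded. Take $\Phi\in\F_j$ and a Schwartz function $\chi$ whose Fourier transform is supported in $[-\ell,\ell]$. Then
\begin{equation}\label{pairing}
\int\overline{\chi(y)}\,\big\langle\Phi,(T(\beta k_y^\eps)-1)\Psi_\eps\big\rangle\,\dd y=\sum_{n\geq1}\frac{\beta^n}{n!}\sqrt{\frac{(n+j)!}{j!}}\,\big\langle\Theta_n^\eps\otimes\Phi,\Pi_{n+j}\Psi_\eps\big\rangle\,,
\end{equation}
where
\[
\Theta^\eps_n(p_1,\dots,p_n):=\Big(\int\chi(y)\prod_i\frac{\phi_\eps(p_i,y)}{\sqrt{4\pi p_i}}\,\dd y\Big)\,e^{\otimes n}\,.
\]
This function vanishes when $\sum p_i>\ell$, and it is bounded by $\|\chi\|_1\prod_i(4\pi p_i)^{-1/2}$. By \eqref{minint} and dominated convergence, $(\sum p_i^{-1})^{-1/2}\Theta_n^\eps$ converges in $L^2$, and its squared norm is at most $\|\chi\|_1^2\,\ell\,n!\,(4\pi)^{-n}$.

Each term of \eqref{pairing} therefore converges to the corresponding term for $B_\beta\Psi$. The $n$-th term is bounded by $C(b^2/4\pi)^{n/2}\binom{n+j}{n}^{1/2}$, which is summable. Hence \eqref{pairing} converges to $\int\overline\chi\,\langle\Phi,B_\beta\Psi\rangle\,\dd y$, boundedly in $\beta$.

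Now multiply by a bounded function of $\beta$ that vanishes near the origin, and integrate against $\nu$. The test vectors so obtained are total in $L^2(\dd\nu\,\dd y;\F)$, and $\chi/\sqrt{w_\eps}\to\chi$ in $L^2$. So, along any sequence on which $V_\eps[\Psi_\eps]$ is bounded, the functions
\[
\sqrt{w_\eps}\,\big(T(\beta k^\eps_y)-1\big)\Psi_\eps\,,
\]
extended by zero outside the support of $\nu_\eps$, converge weakly to $B_\beta(y)\Psi$. This proves $V[\Psi]\leq\liminf V_\eps[\Psi_\eps]$.

\medskip
\noindent\emph{iii) Resolvent convergence.} Closed nonnegative forms $E_\eps$ converge to $E$ in the strong resolvent sense if two conditions hold \cite[Theorem 2.4.1]{Mosco}: $E[\Psi]\leq\liminf E_\eps[\Psi_\eps]$ whenever $\Psi_\eps\to\Psi$ weakly, and every $\Psi$ is the strong limit of some $\Psi_\eps$ with $\limsup E_\eps[\Psi_\eps]\leq E[\Psi]$. The first condition follows from ii), the bound $m^2G\leq H_0$ and the lower semicontinuity of $H_0$. The second follows from i) by a diagonal argument, since $\mathcal{D}$ is a core. The projections $\Pi_0$ and $\Pi_1$ are continuous on $\mathcal{Q}$, so $\mathcal{D}\cap\F_{\geq2}$ is a core for the restricted form, and the same argument applies to $H_\perp$.
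\end{proof}

\end{document}
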